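# Polynomial equilibration of the continuous time cluster algorithm for the random quantum Ising ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** The continuous (imaginary) time cluster algorithm of Rieger and Kawashima is proved to equilibrate in polynomial time for every Ising ferromagnet in a transverse field. For $n$ spins at inverse temperature $\beta$ its relaxation time is at most $C_0M^2\ln(2M)$ sweeps, where $M=n+\beta\sum_i\Gamma_i$ and $C_0$ is a universal constant. The bound depends neither on the lattice nor on the couplings. It also holds for the discrete time algorithm, uniformly in the number of time slices. For the two-dimensional random ferromagnet it covers every disorder realization, in the Griffiths-McCoy phase, at the quantum critical point and in the ordered phase.

---

The low temperature behavior of random transverse Ising models is governed by rare, strongly coupled regions with very long tunneling times [1,2]. The same regions obstruct local Monte-Carlo updates. Rieger and Kawashima [3] therefore formulated the Swendsen-Wang method [4] directly in continuous imaginary time, and used it to find evidence for an infinite dynamical exponent in two dimensions. Their algorithm and its single cluster variant have become standard tools [5,6], but their efficiency has remained an empirical observation.

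For the *classical* ferromagnet, Guo and Jerrum [7] proved that the Swendsen-Wang method mixes in polynomial time on every graph (see [8] for recent improvements). These bounds grow with the number of lattice points and so diverge in the Trotter limit. For the quantum model, Bravyi [9] approximated the partition function in polynomial time, using a finite Trotter step and the different Markov chain of Jerrum and Sinclair [10]. Local worldline updates have been controlled in special cases, such as trees [11], chains with $\beta=O(\ln n)$ [12], and high temperatures or strong fields [13,14]. To our knowledge no polynomial bound is known for the continuous time cluster algorithm itself.

In this letter we prove such a bound for all ferromagnetic couplings, all transverse fields and all temperatures. The first part contains an estimate on the Suzuki-Trotter lattice that is uniform in the time step. In the second part we take the continuous time limit and apply the result to the random model.

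The proof builds on three known ideas:

- decomposing a variance by successive conditioning and bounding each step by a transport flow [15];
- the switching paths of [10], lifted to clusters as in [7,16];
- the martingale estimate for contacts between percolation clusters [17].

What removes the dependence on the Trotter number and on the couplings is to reveal the bonds in time order and to measure clusters by their number of worldline segments.

We consider $n$ spins on an arbitrary graph with Hamiltonian

$$
{\cal H}=-\sum_{\langle ij\rangle}J_{ij}\sigma_i^z\sigma_j^z-\sum_i\Gamma_i\sigma_i^x ,\qquad J_{ij},\Gamma_i\ge0 . \tag{1}
$$

Its worldlines $s_i(\tau)=\pm1$ live on a circle of length $\beta$ and have the distribution

$$
\mu(ds)=\frac1{{\rm Tr}\,e^{-\beta{\cal H}}}\exp\Big(\sum_{\langle ij\rangle}J_{ij}\int_0^\beta s_is_j\,d\tau\Big)\prod_{\rm kinks}\Gamma_i\,d\tau , \tag{2}
$$

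where a kink is a sign change of a worldline. One sweep of the algorithm [3] has three steps.

a) Worldline $i$ is cut at its kinks and at the points of a Poisson process of rate $\Gamma_i$.

b) Bridges between $i$ and $j$ are placed at rate $2J_{ij}$ wherever $s_i=s_j$. Two parallel segments with overlap $t$ are thus joined with probability $1-e^{-2J_{ij}t}$.

c) Each cluster of joined segments receives an independent random sign.

Let $\omega$ be the configuration of cuts and bridges, and let $\nu$ be the law of independent Poisson cuts and bridges with the above rates. Consider the joint distribution of $(s,\omega)$ proportional to $\nu(d\omega)$ times the counting measure on the sign assignments to the clusters of $\omega$ [18,19]. Its $s$-marginal is (2). Steps a) and b) sample $\omega$ given $s$, and step c) samples $s$ given $\omega$. For an observable $f(s)$ put

$$
F(\omega)={\rm E}[f\,|\,\omega],\qquad V(\omega)={\rm Var}(f\,|\,\omega).
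$$

One sweep acts as $Pf={\rm E}[F\,|\,s]$. Hence $P$ is self-adjoint and non-negative on $L^2(\mu)$, and $\langle f,(1-P)f\rangle={\rm E}V$. The relaxation time $t_{\rm rel}$, the inverse of the spectral gap of $P$, is therefore the smallest constant for which ${\rm Var}f\le t_{\rm rel}\,{\rm E}V$ holds for all $f$.

Our result is that *for every Hamiltonian (1) and every $\beta$*

$$
t_{\rm rel}\le C_0M^2\ln(2M),\qquad M=n+\beta\sum_i\Gamma_i , \tag{3}
$$

*with a universal constant $C_0$.* Note that $M$ is the order of the number of segments that the algorithm stores.

We first prove (3) on a lattice of points $(i,k)$ with $k=1,\ldots,L_\tau$. The bonds from $(i,k)$ to $(i,k+1)$ with $k<L_\tau$ are called *time bonds*. The *other* bonds are those within a slice and the $n$ bonds from $(i,L_\tau)$ to $(i,1)$. Each bond $g=ab$ is open ($\omega_g=1$) or closed ($\omega_g=0$), and spins and bonds have the Edwards-Sokal weight [18]

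$$
\prod_{g=ab}\Big[(1-p_g)(1-\omega_g)+p_g\,\omega_g\,{\bf 1}_{s_a=s_b}\Big]. \tag{4}
$$

With $F$ and $V$ defined as before, the claim is that ${\rm Var}f\le C_0M^2\ln(2M)\,{\rm E}V$ whenever

$$
n+\sum_{\text{time bonds}}(1-p_g)\le M . \tag{5}
$$

The probabilities of the other bonds are unrestricted. In the Suzuki-Trotter decomposition with $\Delta\tau=\beta/L_\tau$, a time bond has $1-p_g=\tanh(\Delta\tau\Gamma_i)\le\Delta\tau\Gamma_i$. So (5) holds for every $L_\tau$, and the claim includes the discrete time algorithm of [20]. By continuity we may assume $0<p_g<1$.

We reveal the bonds $e_1,e_2,\ldots$ in time order: first those within slice 1, then the time bonds to slice 2, then those within slice 2, and so on. The bonds from slice $L_\tau$ to slice 1 come last. Let ${\rm E}_j$ be the expectation given the states of $e_1,\ldots,e_j$. The connected components of the revealed open bonds are called *classes*. Under ${\rm E}_j$ the spins and the unrevealed bonds again have a weight of the form (4), on the graph $G_j$ whose vertices are the classes.

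A bond is *idle* if its ends already lie in one class when its turn comes. Time bonds are never idle. Let $e_j=uv$ be not idle, and write $p_j=p_{e_j}$. Let ${\rm E}^0_j$ and ${\rm Cov}^0_j$ refer to the distribution given the earlier bonds and given that $e_j$ is closed. Opening $e_j$ instead conditions the spin distribution on $s_u=s_v$.

Put $m={\rm E}^0_j[s_us_v]$. This is the probability that $u$ and $v$ are connected, so $0\le m\le1$. By (4), the probability $\pi_j$ that $e_j$ is open, given the earlier bonds, has odds $p_j(1+m)/[2(1-p_j)]$. Therefore

$$
p_j/2\le\pi_j\le p_j,\qquad 1-\pi_j\le2(1-p_j). \tag{6}
$$

The conditional means of $f$ for open and closed $e_j$ differ by ${\rm Cov}^0_j(f,s_us_v)/(1+m)$. For an idle bond they do not differ. Summing the squared increments of the martingale ${\rm E}_jf$ gives

$$
{\rm Var}F\le{\rm E}\sum_{e_j=uv\ \text{not idle}}p_j(1-\pi_j)\,\big[{\rm Cov}^0_j(f,s_us_v)\big]^2 . \tag{7}
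$$

Since ${\rm Var}f={\rm Var}F+{\rm E}V$, it remains to bound (7) in terms of ${\rm E}V$. This takes three estimates.

The *first estimate* holds for the weight (4) on any finite graph, with loops and multiple bonds allowed. Fix vertices $u\ne v$ and let $C_u$ be the cluster of $u$. For each other cluster $C$, let $X(C)$ be the sum of $p_g$ over the bonds joining $C$ to $C_u$. Put $Q=\sum_{C\ne C_u}X(C)^2$. Then

$$
|{\rm Cov}(f,s_us_v)|\le{\rm E}\big[(1+2\sqrt Q)\sqrt V\,\big]. \tag{8}
$$

To see this, define $c_{ab}(\omega)={\rm Cov}(f,s_as_b\,|\,\omega)$. It vanishes if $a$ and $b$ are connected, which we write $a\leftrightarrow b$. Otherwise it depends only on their two clusters, and we write $c(C)=c_{ub}$ for $b\in C\ne C_u$. Given $\omega$, the functions $s_us_C$ are orthonormal with mean zero, so $\sum_Cc(C)^2\le V$. Opening a bond $g=ab$ conditions on $s_a=s_b$, which gives

$$
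F(\omega\cup g)-F(\omega)=c_{ab}(\omega). \tag{9}
$$

Moreover ${\rm Cov}(f,s_us_v)={\rm E}\,c_{uv}+{\rm Cov}(F,{\bf 1}_{u\leftrightarrow v})$, and $|c_{uv}|\le\sqrt V$. By the Cauchy-Schwarz inequality, (8) thus follows from

$$
|{\rm Cov}(F,{\bf 1}_{u\leftrightarrow v})|\le2\,{\rm E}\sum_{C\ne C_u}X(C)\,|c(C)| . \tag{10}
$$

We derive (10) from the high temperature expansion. Put $x_g=p_g/(2-p_g)\le p_g$, and $x^\eta=\prod_{g\in\eta}x_g$ for a set of bonds $\eta$. We write $\partial\eta=ab$ if $a$ and $b$ are the only vertices of odd degree in $\eta$. For $a=b$ this means that all degrees are even.

Let $\xi$ be a random set that contains each bond $g$ independently with probability $x_g$. For a function $\Psi(\omega)$ let $\overline\Psi(\eta)$ be the average of $\Psi(\eta\cup\xi)$ over $\xi$. With $Z=\sum_{\partial\eta=\emptyset}x^\eta$ one has [16]

$$
\sum_{\partial\eta=ab}x^\eta\,\overline\Psi(\eta)=Z\,{\rm E}\big[\Psi\,{\bf 1}_{a\leftrightarrow b}\big]. \tag{11}
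$$

Indeed, the coefficient of $\Psi(\omega)$ on the left is $x^\omega\prod_{g\notin\omega}(1-x_g)$ times the number of $\eta\subset\omega$ with $\partial\eta=ab$. On a graph with $N$ vertices this number is $2^{|\omega|-N+k(\omega)}{\bf 1}_{a\leftrightarrow b}$, where $k(\omega)$ counts the clusters. Since $2x_g/(1-x_g)=p_g/(1-p_g)$, the coefficient is proportional to the $\omega$-marginal of (4) times ${\bf 1}_{a\leftrightarrow b}$. The case $a=b$, $\Psi=1$ fixes the constant. In particular $\sum_{\partial\eta=ab}x^\eta\le Z$.

It follows that

$$
Z^2\,{\rm Cov}(F,{\bf 1}_{u\leftrightarrow v})=\sum_{\partial\eta=\emptyset,\ \partial\eta'=uv}x^\eta x^{\eta'}\big[\overline F(\eta')-\overline F(\eta)\big]. \tag{12}
$$

The symmetric difference $\eta\triangle\eta'$ contains a self-avoiding path from $u$ to $v$. Choose one such path $\gamma$ by a rule that depends only on $\eta\triangle\eta'$. The map $(\eta,\eta')\mapsto(\eta'\triangle\gamma,\eta\triangle\gamma)$ is an involution of the pairs in (12), and it preserves their weights. We may therefore replace $\overline F(\eta')$ by $\overline F(\eta\triangle\gamma)$ and telescope the difference along $\gamma$.

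Consider the step that crosses a given bond $g$ from $a$ to $b$. Let $\gamma_0$ be the part of $\gamma$ before this step, and put $\zeta=\eta\triangle\gamma_0$ and $\zeta'=\eta'\triangle\gamma_0$. Then $\partial\zeta=ua$, $\partial\zeta'=av$ and $x^\zeta x^{\zeta'}=x^\eta x^{\eta'}$. The pair $(\zeta,\zeta')$ determines $(\eta,\eta')$, because $\zeta\triangle\zeta'=\eta\triangle\eta'$ determines $\gamma$.

By (9), the step changes $\overline F$ by at most $\overline{|c_{ab}|}(\zeta\setminus g)$ in absolute value. The bond $g$ lies in exactly one of $\zeta$ and $\zeta'$.

- If $g\in\zeta'$, the sum over $\zeta'$ is at most $x_gZ$. By (11), the sum over $\zeta$ is at most $Z\,{\rm E}[|c_{ab}|{\bf 1}_{u\leftrightarrow a}]$.
- If $g\in\zeta$, then $\partial(\zeta\setminus g)=ub$, so the sum over $\zeta$ is at most $x_gZ\,{\rm E}[|c_{ab}|{\bf 1}_{u\leftrightarrow b}]$. The sum over $\zeta'$ is at most $Z$.

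We add both cases, sum over the bonds and their two directions, and use that $c_{ab}=0$ within a cluster. This gives (10).

The *second estimate* controls the weight of the closed bonds that remain to be revealed. Put $y_j=1$ if $e_j$ is a closed time bond, $y_j=p_j$ if $e_j$ is any other closed bond that is not idle, and $y_j=0$ otherwise. Let $Y_j=\sum_{l\ge j}y_l$. Whatever the states of the first $j$ bonds,

$$
{\rm E}_j\,e^{Y_{j+1}/5}\le e^{3M}. \tag{13}
$$

For the proof, let the *front* consist of the highest point on each worldline below which all time bonds have been revealed. The points of the front and of slice 1 are called *anchors*. Let $A$ be the number of classes containing an anchor, so that $1\le A\le2n$.

An open time bond leaves $A$ unchanged, and a closed one raises it by at most one. Any other bond joins two anchors when its turn comes. It lowers $A$ by one if it is open and not idle, and otherwise leaves $A$ unchanged.

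Now follow the quantity $2^A\exp(\sum_ly_l/5)$, where the sum runs over the bonds revealed after step $j$. By (6), a time bond multiplies it on average by at most

$$
1+2(1-p_l)(2e^{1/5}-1)\le e^{3(1-p_l)} .
$$

Any other bond that is not idle multiplies it on average by

$$
\tfrac12\pi_l+(1-\pi_l)e^{p_l/5}\le1-\tfrac12\pi_l+\tfrac14p_l\le1 .
$$

The initial value is at most $4^n$, so (13) follows from (5).

The *third estimate* bounds the contacts between clusters. For the quantity $Q$ of the graph $G_j$, any vertex $u$, and any states of the first $j$ bonds,

$$
{\rm E}_j\big[Q\,{\bf 1}_{Y_{j+1}\le30M}\big]\le216\,M\,(7+\log_2M). \tag{14}
$$

In its proof, "bond" always means a bond of $G_j$. A *root* is either an anchor after step $j$ or the upper end of a closed time bond. The *run* of a root consists of the root and the points reached from it by moving upward along open time bonds. Every end of a bond lies in exactly one run.

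Let $\rho(C)$ be the number of roots in the cluster $C$. Then $\rho(C)\ge1$ whenever $X(C)>0$. At most $2\rho(C)$ closed time bonds touch $C$, namely one below and one above each run. On the event in (14) we have $\rho(C)\le32M$. By (5) and (6), the expected total number of roots is at most $2M$.

Condition now on the spins. The bonds become independent, and $g=ab$ is open with probability $q_g=p_g{\bf 1}_{s_a=s_b}$. Let $\tilde X(C)$ be defined like $X(C)$ with $q_g$ in place of $p_g$. Given $\omega$, it equals $X(C)$ or $0$ with probability $1/2$ each. Hence the left side of (14) is at most

$$
2\,{\rm E}_j\sum_{\text{roots }w\notin C_u}\frac{\tilde X(C_w)^2}{\rho(C_w)}\,{\bf 1}_{\rho(C_w)\le32M}. \tag{15}
$$

Fix an anchor $w$ and explore its cluster $C_w$, starting from the class of $w$. At each stage examine the first unexamined bond with exactly one visited end, in a fixed order that puts the time bonds first. If this bond is open, visit the class at its other end.

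Call it an *event* when a time bond is found closed or another bond is found open. Bonds of the latter kind are examined only when the visited set contains every run that it meets. Each open one therefore leads to a new run, and there are at most $3\rho(C_w)$ events in all.

The sum $h=\sum(q_g-\omega_g)$ over the examined bonds is a martingale. Each increment has variance $q_g(1-q_g)$, which is at most the probability of an event at that stage. Stopping after $3r+1$ events gives, for every integer $r\ge1$,

$$
{\rm E}_j\big[h^2\,{\bf 1}_{\rho(C_w)\le r}\,\big|\,s\big]\le3r+1\le4r . \tag{16}
$$

For $w\notin C_u$, let $h'$ be the corresponding sum when the exploration ignores all bonds touching $C_u$. Given $C_u$, the remaining bonds are still independent, so $h'{\bf 1}_{w\notin C_u}$ also satisfies (16). The two explorations differ exactly by the bonds joining $C_w$ to $C_u$. All of these are closed, and the first exploration examines all of them. Thus $\tilde X(C_w)=h-h'$.

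If instead the root $w$ is the upper end of a time bond, we condition on that bond being closed and set its $q_g$ to zero in the explorations. The same argument then gives $0\le\tilde X(C_w)\le|h-h'|+1$.

In both cases the conditional mean of $\tilde X(C_w)^2$ on the event $\{w\notin C_u,\ \rho(C_w)\le r\}$ is at most $3(4r+4r+1)\le27r$. Each range $r/2<\rho(C_w)\le r$, with $r=1,2,4,\ldots$, therefore contributes at most 54 per root to the sum in (15). There are at most $7+\log_2M$ such ranges and on average at most $2M$ roots. This proves (14).

We can now bound (7). Apply (8) on $G_j$ with $e_j$ closed, and use the Cauchy-Schwarz inequality in the form

$$
\big[{\rm Cov}^0_j(f,s_us_v)\big]^2\le\kappa_j\,{\rm E}^0_j\Big[\frac{MV}{(M+Y_j)^2}\Big],\qquad
\kappa_j=\frac5M\,{\rm E}^0_j\big[(1+Q)(M+Y_j)^2\big]. \tag{17}
$$

Write $Y=Y_{j+1}$, so that $Y_j\le1+Y$. On $\{Y\le30M\}$ we have $M+Y_j\le32M$. By (14), this event contributes at most a constant times $M^2\ln(2M)$ to $\kappa_j$.

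A bond joining two different clusters is closed and not idle, so $\sum_CX(C)\le Y$ and $Q\le Y^2$. On $\{Y>30M\}$ the integrand in $\kappa_j$ is therefore at most a constant times $Y^4$, and hence at most a constant times $e^{Y/5-3M}$. By (13), this event contributes only a constant.

Altogether $\kappa_j\le\kappa=C_1M^2\ln(2M)$ with a universal $C_1$, for every $j$ and every history. A closed bond that is not idle has $p_j\le y_j$. Inserting (17) into (7) thus yields

$$
{\rm Var}F\le\kappa\,{\rm E}\Big[V\sum_j\frac{My_j}{(M+Y_j)^2}\Big]\le\kappa\,{\rm E}V . \tag{18}
$$

The last step uses $y_j=Y_j-Y_{j+1}$, which bounds the sum by $\int_0^\infty M(M+y)^{-2}dy=1$ in every configuration. Hence ${\rm Var}f\le(1+\kappa)\,{\rm E}V$, which is the claim for discrete time.

We turn to the limit $\Delta\tau\to0$. Divide the circle into $L_\tau$ equal intervals, and place the point $(i,k)$ at the beginning of the $k$-th one. Given cuts and bridges drawn from $\nu$, close the bond above $(i,k)$ if worldline $i$ has a cut in that interval. Open the bond from $(i,k)$ to $(j,k)$ if the interval contains a bridge between $i$ and $j$. These bonds are independent, with $1-p_g=1-e^{-\Gamma_i\Delta\tau}$ in the time direction, so (5) holds. Multiplying by the counting measure on the cluster signs gives (4).

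For almost every $\omega$ and all sufficiently large $L_\tau$, no interval contains more than one cut or bridge. The discrete and continuous clusters are then in one-to-one correspondence. For each choice of their signs, the discrete worldlines, regarded as step functions, converge in $L^1$ to the continuous ones. The number of sign assignments is always at most $2^{n+\#{\rm cuts}}$, which is integrable with respect to $\nu$.

By dominated convergence, ${\rm Var}f$ and ${\rm E}V$ converge to their continuous time values for every bounded $f$ that is continuous in the $L^1$ distance. Such functions are dense in $L^2(\mu)$, and both quantities are continuous on that space. This completes the proof of (3).

The bound also controls the initial equilibration. The lowest eigenvalue of (1) is at least $-\sum J_{ij}-\sum\Gamma_i$. By (2), the configuration with all worldlines up therefore has probability at least $2^{-n}e^{-\beta\sum_i\Gamma_i}\ge e^{-M}$. If the algorithm starts there, its total variation distance from equilibrium after $t$ sweeps is at most $\frac12\exp(M/2-t/t_{\rm rel})$. A distance $\varepsilon$ is reached after

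$$
t\le\Big\lceil C_0M^2\ln(2M)\,\Big(\frac M2+\ln\frac1\varepsilon\Big)\Big\rceil \tag{19}
$$

sweeps. Each cut becomes a kink with probability at most $1/2$, so the mean number of kinks never exceeds $\beta\sum_i\Gamma_i$ during this run. With bounded coordination number, a sweep then costs $O(M)$ operations on average, however large the couplings are.

Now consider the random model of [3], an $L\times L$ square lattice with $J_{ij}$ uniform in $(0,1)$ and $\Gamma_i$ uniform in $(0,\Gamma)$. Here $M\le L^2(1+\beta\Gamma)$, so *every* disorder realization satisfies

$$
t_{\rm rel}\le C_0L^4(1+\beta\Gamma)^2\ln\big[2L^2(1+\beta\Gamma)\big]. \tag{20}
$$

This includes the rare samples that determine the Griffiths-McCoy tails. It also requires no knowledge of the critical field, for which the estimates $4.2$ [3] and $7.52$ [21] disagree.

These tails are measured through the local susceptibility $\chi_i=\beta\langle m_i^2\rangle$, where $m_i=\beta^{-1}\int_0^\beta s_i\,d\tau$. Since $0\le m_i^2\le1$, an average of $m_i^2$ over $t$ equilibrium sweeps has variance at most $2t_{\rm rel}\langle m_i^2\rangle/t$. By Griffiths' inequality, $\langle m_i^2\rangle$ is at least its value for an isolated spin, which is $\tanh(\beta\Gamma_i)/(\beta\Gamma_i)\ge1/(1+\beta\Gamma_i)$. Each $\chi_i$ is therefore obtained with relative root mean square error $\varepsilon$ from $2t_{\rm rel}(1+\beta\Gamma)/\varepsilon^2$ sweeps.

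To summarize, the continuous time cluster algorithm equilibrates every transverse Ising ferromagnet in a number of sweeps that is polynomial in its memory requirement $M$. No arrangement of strong bonds and weak fields can trap it for longer. We do not claim that the power of $M$ is optimal. Some power is needed in the mixing time, which is of order $n^{1/4}$ for the critical classical model on the complete graph [22].

The result concerns the algorithm of [3]; it does not prove that $z=\infty$ in two dimensions. If activated scaling holds, reaching the critical ground state requires $\ln\beta\sim L^\psi$, and the bound (20) grows accordingly. At any given $L$ and $\beta$, however, equilibration costs only a polynomial number of sweeps.
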